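\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\operatorname{LL}}
\newcommand{\supp}{\operatorname{supp}}

\title{\bf The sharp heat kernel threshold for the Liouville property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the return probabilities $p_{2n}$ of the random walk on a group must be in order to force the walk to have zero speed. Every transitive graph with $p_{2n}\geq \exp[-o(\sqrt{n\log\log n})]$ is Liouville, while there is a solvable group with $p_{2n}=\exp[-\Theta(\sqrt{n\log\log n})]$ on which the walk has positive speed for every finite generating set. This closes the gap between the theorem of Peres and Zheng and the examples of Kotowski and Vir\'ag. Both statements are quantitative: we prove a new inequality bounding the entropy of the walk in terms of the spectral profile, and show that it is attained up to constants throughout the critical window. For instance, the largest entropy compatible with $p_{2n}\geq \exp[-C\sqrt n]$ is of order $n/\log\log n$. It also follows that groups with at most exponential F\o lner function are Liouville, and that the small-ball probabilities $\P(d(X_0,X_n)\leq \eps n)$ of a walk with positive speed can decay as slowly as a power of $\log n$.
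\end{abstract}

\section{A sharp entropy bound and its consequences}
\label{sec:intro}

This paper is about the extent to which the \emph{spectral profile} of a group, or equivalently its heat kernel decay, limits the \emph{entropy} and \emph{speed} of its random walk. Our first theorem is an inequality valid on every transitive graph.

\begin{theorem}
\label{thm:main}
Let $G$ be an infinite, connected, locally finite, transitive graph with spectral profile $\Lambda$, and let $X$ be the simple random walk on $G$. There exists $n_0$, depending only on the degree of $G$, such that
\[
H(X_n)\leq \frac{17\,n}{\log\log n}\,\max\Bigl\{1,\ \sup_{1\leq x\leq n}x\Lambda(e^x)\Bigr\}
\qquad\text{for every $n\geq n_0$.}
\]
\end{theorem}

A version for walks that are not nearest-neighbour is given in Theorem~\ref{thm:general}. Since $H(X_n)=O(n)$ always holds, the inequality has content when $x\Lambda(e^x)$ grows more slowly than $\log\log x$. Our second theorem shows that the iterated logarithm is not an artefact of the proof. Write $\LL(x)=\log\log(x+16)$, and call a function $\kappa:[1,\infty)\to[1,\infty)$ \textbf{admissible} if $\kappa$ is non-decreasing and $\kappa/\LL$ is non-increasing. The two extreme examples are $\kappa=1$ and $\kappa=\LL$.

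\begin{theorem}
\label{thm:examples}
For each admissible $\kappa$ there is a three-generated solvable group $\Gamma_\kappa$, of derived length at most three, with the following property. If $\mu$ is any symmetric, finitely supported probability measure whose support generates $\Gamma_\kappa$, then the $\mu$-random walk satisfies
\[
\Lambda(e^x)\asymp \frac{\kappa(x)}{x},\qquad -\log p_{2n}\asymp\sqrt{n\kappa(n)},\qquad\text{and}\qquad H(X_n)\asymp\frac{n\,\kappa(n)}{\log\log n}
\]
as $x,n\to\infty$.
\end{theorem}

The rest of this section defines the terms used above, describes earlier work, and derives several corollaries. General references are \cite{LP,Zheng}.

\subsection{Background and definitions}

Let $Q$ be a symmetric stochastic matrix on a countable set $V$ that is invariant under a transitive group of permutations of $V$. Let $X$ be the associated walk started at $o\in V$, and write $p_n=Q^n(o,o)$. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants, and use $c$ and $C$ for positive constants that may change from line to line.

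\medskip\noindent\textbf{Spectral and isoperimetric profiles.}
Let $\cE(f)=\langle (I-Q)f,f\rangle$ be the Dirichlet form. For $v\geq1$ the \textbf{spectral profile} and \textbf{isoperimetric profile} are
\[
\Lambda(v)=\inf\Bigl\{\frac{\cE(f)}{\|f\|_2^2}: 0<|\supp f|\leq v\Bigr\},
\qquad
\Phi(v)=\inf\Bigl\{\frac1{|W|}\sum_{x\in W,\,y\notin W}Q(x,y):0<|W|\leq v\Bigr\}.
\]
They satisfy Cheeger's inequality $\frac12\Phi^2\leq\Lambda\leq\Phi\leq 1$. Lower bounds on return probabilities give upper bounds on $\Lambda$ \cite{Coulhon}. We will use this in the form
\begin{equation}
\label{eq:conversion}
x\Lambda(e^x)\leq 16\max\Bigl\{1,\ \max_{1\leq m\leq x^2}\frac{(\log p_{2m})^2}{m}\Bigr\}\qquad (x\geq1),
\end{equation}
which is proven in Lemma~\ref{lem:Nash}.

\medskip\noindent\textbf{Entropy, speed, and the Liouville property.}
The \textbf{entropy} of the walk is $H(X_n)=\E[-\log Q^n(X_0,X_n)]$. It is subadditive, so that $H(X_n)/n$ converges. For simple random walk on a transitive graph, $d(X_0,X_n)/n$ converges almost surely to a constant called the \textbf{speed}. The graph is \textbf{Liouville} if all its bounded harmonic functions are constant. The Liouville property, the estimate $H(X_n)=o(n)$, and the vanishing of the speed are all equivalent; see \cite{KV,KW} and \cite[Chapter 14]{LP}. We will also use the Varopoulos--Carne bound \cite[Chapter 13]{LP}, which states that simple random walk on a regular graph satisfies
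\begin{equation}
\label{eq:VC}
Q^n(x,y)\leq 2\exp\bigl[-d(x,y)^2/2n\bigr].
\end{equation}

\medskip\noindent\textbf{Relation between heat kernel decay and speed.}
Hutchcroft \cite{Hutchcroft} proved upper bounds on the small-ball probabilities $\P(d(X_0,X_n)\leq r)$ in terms of $\Lambda$ and $\Phi$, and so gave conditions on the profiles that force the walk to move quickly. We consider the opposite question of which profiles force it to move slowly.

It is known that the critical exponent for this question is $1/2$. Saloff-Coste and Zheng \cite{SCZ} proved that a group is Liouville if $p_{2n}\geq\exp[-Cn^\beta]$ for some $\beta<1/2$; see also Gournay \cite{Gournay}. Peres and Zheng \cite{PZ} weakened the hypothesis to $p_{2n}\geq\exp[-o(n^{1/2})]$. They also proved the bound $H(X_n)=O(n^{\beta/(1-\beta)})$ for $\beta<1/2$, which becomes trivial as $\beta\uparrow1/2$. In the other direction, Kotowski and Vir\'ag \cite{KoV} constructed a non-Liouville group with $p_{2n}\geq\exp[-n^{1/2+o(1)}]$. The standard example at the critical exponent is the lamplighter group $\Z_2\wr\Z^2$, which has $-\log p_{2n}\asymp\sqrt n$ and $H(X_n)\asymp n/\log n$ \cite{Erschler03}. To our knowledge, the location of the transition within the window $\exp[-n^{1/2+o(1)}]$ had not been determined.

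\subsection{Consequences of Theorems \ref{thm:main} and \ref{thm:examples}}

All graphs below are infinite, connected, and locally finite.

\medskip\noindent\textbf{Which heat kernels force zero speed?}
The two theorems together give a complete answer.

\begin{corollary}
\label{cor:threshold}
Let $\kappa:[1,\infty)\to[1,\infty)$ be any non-decreasing function. The following are equivalent.
\begin{enumerate}
\item Every transitive graph with $-\log p_{2n}=O(\sqrt{n\kappa(n)})$ is Liouville.
\item Every Cayley graph of a solvable group with $-\log p_{2n}=O(\sqrt{n\kappa(n)})$ is Liouville.
\item $\liminf_{n\to\infty}\kappa(n)/\log\log n=0$.
\end{enumerate}
Moreover, every transitive graph with $-\log p_{2n}=o(\sqrt{n\log\log n})$ is Liouville.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:threshold} given Theorems \ref{thm:main} and \ref{thm:examples}]
By Theorem~\ref{thm:main} and \eqref{eq:conversion}, for all large $n$ we have
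\begin{equation}
\label{eq:entropy_return}
H(X_n)\leq \frac{Cn}{\log\log n}\max\Bigl\{1,\ \max_{1\leq m\leq n^2}\frac{(\log p_{2m})^2}{m}\Bigr\}.
\end{equation}
This proves the final claim. If $-\log p_{2n}=O(\sqrt{n\kappa(n)})$, it gives $H(X_n)/n=O(\kappa(n^2)/\log\log n)$. Under (3) the right hand side has lower limit zero, and (1) follows since $H(X_n)/n$ converges. Clearly (1) implies (2). If (3) fails, then any Cayley graph of $\Gamma_{\LL}$ has $-\log p_{2n}=O(\sqrt{n\kappa(n)})$ and $H(X_n)\asymp n$, so that (2) fails.
\end{proof}

\begin{remark}
A lamplighter group with finite lamps is Liouville exactly when its base is recurrent. By analogy with the Nash-Williams criterion, one might therefore expect the condition $\sum_n(\log p_{2n})^{-2}=\infty$ to imply the Liouville property in general. The group $\Gamma_{\LL}$ shows that it does not. The threshold is instead of the same nature as Chung's law of the iterated logarithm.
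\end{remark}

\noindent\textbf{Entropy at the critical exponent.}
At the critical exponent the bound \eqref{eq:entropy_return} is optimal, and the planar lamplighter group is far from being the extremal example.

\begin{corollary}
\label{cor:critical}
If a transitive graph satisfies $-\log p_{2n}=O(\sqrt n)$, then
\[
H(X_n)=O\Bigl(\frac n{\log\log n}\Bigr)\qquad\text{and}\qquad \E\, d(X_0,X_n)=O\Bigl(\frac{n}{\sqrt{\log\log n}}\Bigr).
\]
There is a Cayley graph with $-\log p_{2n}\asymp\sqrt n$ and $H(X_n)\asymp n/\log\log n$.
\end{corollary}

\begin{proof}
The entropy bound follows from \eqref{eq:entropy_return}. Taking logarithms and expectations in \eqref{eq:VC} gives $\E\, d(X_0,X_n)^2\leq 2n(H(X_n)+\log 2)$, which yields the second bound. For the example, take $\kappa=1$ in Theorem~\ref{thm:examples}.
\end{proof}

\noindent\textbf{Small-ball estimates for walks with positive speed.}
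The next corollary describes how slowly the small-ball probabilities of a ballistic walk can decay at the linear scale. Its first part is an elementary universal estimate. Its second part shows that no universal estimate can give faster than polylogarithmic decay.

\begin{corollary}
\label{cor:smallball}
If the walk on a transitive graph has speed $\ell>0$, then
\[
\sum_{k\geq1}\P\bigl(d(X_0,X_{2^k})\leq\eps 2^k\bigr)<\infty\qquad\text{for every $\eps<\ell$.}
\]
There exist a Cayley graph with positive speed and a constant $C$ such that, for each $0<\eps\leq1$ and all sufficiently large $n$,
\[
\P\bigl(d(X_0,X_n)\leq\eps n\bigr)\geq(\log n)^{-C/\eps^2}.
\]
\end{corollary}

\begin{proof}
The random variables $d(X_{2^k},X_{2^{k+1}})$ are independent and distributed as $d(X_0,X_{2^k})$. By the triangle inequality they are almost surely at least $(\ell-o(1))2^k$. The first claim therefore follows from the second Borel--Cantelli lemma. For the second claim, take a Cayley graph of $\Gamma_{\LL}$ and apply \eqref{eq:ball_lower} below with $x=\eps^2n/4$, noting that $n\Lambda(e^x)\leq C\eps^{-2}\log\log n$ for large $n$.
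\end{proof}

\noindent\textbf{Isoperimetry and Cheeger's inequality.}
Since $\Lambda\leq\Phi$, Theorem~\ref{thm:main} has the following immediate consequence.

\begin{corollary}
\label{cor:Folner}
A transitive graph with $\Phi(v)=o(\log\log\log v/\log v)$ is Liouville. In particular, if a finitely generated group has at most exponential F\o lner function, meaning that $\Phi(v)=O(1/\log v)$, then all of its Cayley graphs are Liouville.
\end{corollary}

Hutchcroft \cite[Section 1.2]{Hutchcroft} deduced from his small-ball inequality that an amenable group saturating the \emph{upper} Cheeger bound $\Lambda\leq\Phi$ must have positive speed. Corollary~\ref{cor:Folner} therefore rules out such saturation whenever $\Phi(v)=o(\log\log\log v/\log v)$.

We stress that Corollary~\ref{cor:Folner}, unlike Corollary~\ref{cor:threshold}, is not claimed to be sharp. For the non-Liouville group $\Gamma_{\LL}$, Cheeger's inequality gives only $\Phi(v)=O(\sqrt{\log\log\log v/\log v})$, and we do not locate the isoperimetric threshold between these two rates.

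\section{Proof of the entropy bound}
\label{sec:proof}

We prove the following more general form of Theorem~\ref{thm:main}. For simple random walk one may take $\sigma$ to be the logarithm of the degree.

\begin{theorem}
\label{thm:general}
Let $Q$ be a symmetric stochastic matrix on a countable set $V$ that is invariant under a transitive group of permutations, and suppose that $\sum_yQ(o,y)(\log Q(o,y))^2\leq\sigma^2<\infty$. Then the inequality of Theorem~\ref{thm:main} holds for all $n\geq n_0(\sigma)$.
\end{theorem}

The idea is as follows. If $x\Lambda(e^x)\leq K$, then with probability at least $e^{-O(K/\eps)}$ the walk spends its first $n$ steps in a set of size $e^{\eps n}$, and on this event its position carries little information. A single scale thus lowers the entropy rate only slightly, but there are about $\log n$ scales and their effects multiply. Confinement events were used to prove the Liouville property in \cite{PZ} and, for group extensions, in the cautiousness criterion of Erschler and Frisch \cite{EF}. The new point is to accumulate events of vanishing probability over many scales.

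For $0\leq a\leq b$, let $I_{a,b}=-\log Q^{b-a}(X_a,X_b)\geq0$, and write $I_n=I_{0,n}$ and $h(n)=\E I_n/n=H(X_n)/n$. We have $I_{a,c}\leq I_{a,b}+I_{b,c}$ whenever $a\leq b\leq c$. By transitivity, the conditional law of $I_{a,b}$ given $X_0,\ldots,X_a$ is the law of $I_{b-a}$. In particular $\E I_n^2\leq\sigma^2n^2$ and $h(n)\leq\sigma$.

\begin{lemma}
\label{lem:confinement}
For all $n\geq1$ and $x\geq0$ we have
\begin{equation}
\label{eq:info_lower}
\P(I_n\leq 2x)\geq(1-\Lambda(e^x))^n-e^{-x}.
\end{equation}
For simple random walk on a transitive graph we also have
\begin{equation}
\label{eq:ball_lower}
\P\bigl(d(X_0,X_n)\leq2\sqrt{nx}\bigr)\geq(1-\Lambda(e^x))^n-2e^{-x}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a non-empty set with $|W|\leq e^x$, and let $\rho$ be the largest eigenvalue of the restriction $Q_W$ of $Q$ to $W$. Let $f\geq0$ be a corresponding eigenfunction whose maximum is $1$, attained at $v$. Then $\P_v(X_n\in W)\geq Q_W^nf(v)=\rho^n$. On the other hand,
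\[
\P_v(X_n\in W,\ I_n>2x)\leq|W|e^{-2x}\leq e^{-x}.
\]
The law of $I_n$ does not depend on the starting point, and the supremum of $\rho$ over all choices of $W$ is $1-\Lambda(e^x)$. This proves \eqref{eq:info_lower}. The proof of \eqref{eq:ball_lower} is the same, using \eqref{eq:VC} to bound $\P_v(X_n\in W,\ d(v,X_n)>2\sqrt{nx})$ by $2|W|e^{-2x}$.
\end{proof}

\begin{lemma}
\label{lem:deficiency}
Let $m,N\geq1$. If $\P(I_{mN}\leq mNh(N)/2)\geq p$, then $h(mN)\leq(1-p/2)h(N)+\sigma m^{-1/2}$.
\end{lemma}

\begin{proof}
Let $A=\{I_{mN}\leq mNh(N)/2\}$ and $Z=\sum_{i=1}^mI_{(i-1)N,iN}$. Then $Z\geq I_{mN}$, and $Z$ is a sum of $m$ independent random variables, with $\E Z=mNh(N)$ and $\operatorname{Var}Z\leq m\sigma^2N^2$. Hence
\[
mN\bigl(h(N)-h(mN)\bigr)=\E[Z-I_{mN}]\geq\E\bigl[(Z-\tfrac12\E Z)\mathbf 1_A\bigr]\geq\frac p2\,\E Z-\E|Z-\E Z|\geq\frac p2\,mNh(N)-\sigma N\sqrt m. \qedhere
\]
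\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Throughout the proof $n$ is sufficiently large in terms of $\sigma$. Set
\[
K=\max\Bigl\{1,\sup_{1\leq x\leq n}x\Lambda(e^x)\Bigr\},\qquad L=\log n,\qquad\eps=\frac{4K}{\log L},\qquad m=\lceil L^4\rceil,\qquad p=\frac1{2\sqrt L}.
\]
We may assume that $\eps\leq\sigma$, since otherwise the claim follows from $h(n)\leq\sigma$. Let $\mathcal N$ be the set of powers of $m$ lying in $[n^{1/4},n^{1/2}]$. It has at least $1+L/(20\log L)$ elements.

\medskip\noindent\textbf{The loss at one scale.}
Suppose that $N\in\mathcal N$ satisfies $h(N)>4\eps$, and let $x=\eps mN$. Since $4/\log L\leq\eps\leq\sigma$, we have $1\leq x\leq n$ and $e^{-x}\leq p$. It follows that
\[
\Lambda(e^x)\leq\frac Kx=\frac{\log L}{4mN}\leq\frac12.
\]
Using \eqref{eq:info_lower} and the inequality $1-u\geq e^{-2u}$ for $0\leq u\leq1/2$, we obtain
\[
\P\bigl(I_{mN}\leq mNh(N)/2\bigr)\geq\P(I_{mN}\leq2x)\geq L^{-1/2}-e^{-x}\geq p.
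\]
Lemma~\ref{lem:deficiency} now gives
\begin{equation}
\label{eq:one_scale}
h(mN)\leq(1-p/2)h(N)+\sigma L^{-2}\leq(1-p/4)h(N),
\end{equation}
where the last step uses that $h(N)\geq16/\log L$.

\medskip\noindent\textbf{Combining the scales.}
If $h(N)>4\eps$ held for every $N\in\mathcal N$, then iterating \eqref{eq:one_scale} would show that the largest element $N$ of $\mathcal N$ satisfies
\[
h(N)\leq\sigma\exp\Bigl[-\frac{\sqrt L}{160\log L}\Bigr]<\frac{16}{\log L}\leq4\eps,
\]
a contradiction. Thus $h(N)\leq4\eps$ for some $N\leq\sqrt n$. Subadditivity gives $h(n)\leq h(N)+\sigma N/n\leq17K/\log L$, as required.
\end{proof}

We end this section with the standard truncation argument behind \eqref{eq:conversion}; compare \cite{Coulhon}.

\begin{lemma}
\label{lem:Nash}
If $n\geq1$ and $p_{2n}\geq e^{-\phi}$, then $\Lambda(16e^\phi)\leq4\phi/n$. Consequently \eqref{eq:conversion} holds.
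\end{lemma}

\begin{proof}
The sequence $p_{2k}=\|Q^k\delta_o\|_2^2$ is log-convex by Cauchy--Schwarz, so that $p_{2n+2}/p_{2n}\geq p_{2n}^{1/n}\geq1-\phi/n$. Let $f=Q^n\delta_o$ and $g=f+Qf$. Then $g\geq0$, $\|g\|_1=2$, $\|g\|_2^2\geq p_{2n}$, and
\[
\cE(g)=\langle(I-Q^2)(I+Q)f,f\rangle\leq2(p_{2n}-p_{2n+2})\leq\frac{2\phi}np_{2n}.
\]
Put $s=\|g\|_2^2/8$. The function $(g-s)_+$ has Dirichlet energy at most $\cE(g)$, squared norm at least $\|g\|_2^2-2s\|g\|_1=\|g\|_2^2/2$, and support of size at most $2/s\leq16e^\phi$. This proves the first claim.

Now write the right hand side of \eqref{eq:conversion} as $16K$. Since $\Lambda\leq1$, we may assume that $x>16K$. Then $m=\lfloor x^2/4K\rfloor$ satisfies $x^2/8K\leq m\leq x^2$ and $p_{2m}\geq e^{-\sqrt{mK}}\geq e^{-x/2}$. Hence $\Lambda(e^x)\leq\Lambda(16e^{x/2})\leq2x/m\leq16K/x$.
\end{proof}

\section{The bound is attained by solvable groups}
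\label{sec:examples}

In this section we prove Theorem~\ref{thm:examples}. The groups are lamplighter groups over $\Z$ with a second layer of lamps, each of which holds an element of a field of characteristic two. While the walker stays within distance $r$ of a given lamp, that lamp takes values in a subfield of dimension about $r\kappa(r)$. This keeps the return probability large.

Each long excursion of the walker multiplies all later contributions to the lamp by a nearly random field element. As a result, new contributions are unlikely to erase old ones until the subfield is nearly full. The lamp typically receives about $r$ contributions before the walker reaches distance $r$, so that it fills up with probability about $e^{-\kappa(r)}$. These probabilities become summable over dyadic $r$ when $\kappa$ is a large multiple of $\log\log r$.

Bounding entropy from below by the dimension of a span, after conditioning on the walk in a quotient, is a method of Erschler \cite{Erschler04} and Erschler and Frisch \cite{EF}. The use of multiplication in a finite field to avoid collisions is borrowed from universal hashing \cite{CW}.

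\medskip\noindent\textbf{The construction.}
Fix an admissible $\kappa$. Admissibility implies that $\kappa\leq\kappa(1)\LL$, and that $\kappa(x)\asymp\kappa(y)$ whenever $\log(x+1)\asymp\log(y+1)$. For $j\geq1$, let $k_j$ be the least power of two with $k_j\geq2\kappa(2^j)$, and let $N_j=2^{j-1}k_j$. Then
\begin{equation}
\label{eq:kj}
2\leq k_j\leq4\kappa(2^j),\qquad 2^{k_j}\leq(j+2)^C,\qquad\text{and}\qquad N_j\text{ divides }N_{j+1}.
\end{equation}
Let $\K$ be the algebraic closure of $\F_2$, and let $\K_j$ be its subfield of order $2^{N_j}$, so that $\K_1\subseteq\K_2\subseteq\cdots$. Choose a generator $\gamma_j$ of the cyclic group $\K_j^\times$, and define $\theta_y$ for $y\geq1$ by
\[
\theta_{2^{j-1}+i}=\gamma_j^{2^{ik_j}}\qquad(j\geq1,\ 0\leq i<2^{j-1}).
\]
For $z\in\Z$ and finitely supported $\eta:\Z\to\Z$, let
\[
\Theta_z(\eta)=\prod_{y\geq1}\theta_y^{\eta(z+y)}\in\K^\times.
\]
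The group $\Z\wr\Z$ consists of pairs $(\eta,x)$ with the product $(\eta,x)(\eta',x')=(\eta+\eta'(\cdot-x),x+x')$. It acts linearly on the space $M$ of finitely supported functions $\omega:\Z\to\K$ by
\[
\bigl((\eta,x)\cdot\omega\bigr)(z)=\Theta_z(\eta)\,\omega(z-x).
\]
We define $\Gamma=\Gamma_\kappa$ to be the subgroup of $M\rtimes(\Z\wr\Z)$ generated by
\[
a=(\delta_0,0,0),\qquad b=(0,\delta_0,0),\qquad t=(0,0,1).
\]
It is solvable of derived length at most three. Multiplying $(\omega,\eta,x)$ on the right by $t$ increases $x$ by one, multiplying by $b$ adds $\delta_x$ to $\eta$, and multiplying by $a$ adds $\Theta_x(\eta)\delta_x$ to $\omega$.

Given a symmetric, finitely supported, generating measure on $\Gamma$, we write the walk as $X_i=(\omega_i,\eta_i,S_i)$. Then $S$ is a symmetric, irreducible walk on $\Z$ with bounded steps. Writing $T_y=\inf\{i\geq1:S_i=y\}$, we have the standard estimates \cite[Chapters 4--6]{LL}
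\begin{equation}
\label{eq:gambler}
\P_0(T_y<T_0)\geq\frac cy\qquad\text{and}\qquad\P_z(T_0<T_y)\leq\frac Cy\qquad\text{for all $z\geq y\geq1$,}
\end{equation}
together with $\P_0(\max_{i\leq n}|S_i|\leq r)\geq ce^{-Cn/r^2}$ for all large $r$ and all $n$.

\begin{prop}
\label{prop:profile}
Every symmetric, finitely supported, generating measure on $\Gamma_\kappa$ satisfies $\Lambda(e^x)\asymp\kappa(x)/x$ and $-\log p_{2n}\asymp\sqrt{n\kappa(n)}$.
\end{prop}

\begin{proof}
Let $R$ be such that every element of the support has word length at most $R$ in $a,b,t$.

\medskip\noindent\textbf{Upper bounds.}
Let $r=\lceil(n/\kappa(n))^{1/4}\rceil$ and $r'=r+R$, and let $j$ be minimal with $2^j>2r'$. Let $W$ be the set of triples $(\omega,\eta,x)$ such that $|x|\leq r'$, both $\omega$ and $\eta$ are supported in $[-r',r']$, $|\eta|\leq Rn$ everywhere, and $\omega$ takes values in $\K_j$. Expanding each step as a word in $a,b,t$, we see that $X_n\in W$ whenever $\max_{i\leq n}|S_i|\leq r$. Moreover
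\[
\log|W|\leq C(r\log n+rN_j)\leq C\sqrt{n\kappa(n)}.
\]
By Cauchy--Schwarz,
\[
p_{2n}\geq\frac{\P(X_n\in W)^2}{|W|}\geq\exp\bigl[-C\sqrt{n\kappa(n)}\bigr].
\]
It follows from \eqref{eq:conversion} that $x\Lambda(e^x)\leq C\kappa(x^2)\leq C\kappa(x)$.

\medskip\noindent\textbf{Lower bounds.}
Let $j$ be large. For $0\leq z<2^j$ and $0\leq i<N_j$, consider $a_{z,i}=(\gamma_j^i\delta_z,0,0)$. We have $a_{z,i}=t^zwaw^{-1}t^{-z}$, where $w=(0,\eta,0)$ and $\eta$ records the base-$2^{k_j}$ digits of $i$ at the sites $2^{j-1},2^{j-1}+1,\ldots$. There are $O(j)$ such digits, so by \eqref{eq:kj} each $a_{z,i}$ has word length at most $C2^j$. Hence every finitely supported $f$ satisfies
\[
\|f-f(\cdot\,a_{z,i})\|_2^2\leq C4^j\cE(f).
\]
Since $\gamma_j$ has degree $N_j$ over $\F_2$, the elements $a_{z,i}$ form a basis of a subgroup $A\cong\Z_2^{D_j}$, where $D_j=2^jN_j\asymp4^j\kappa(2^j)$.

Suppose that $f\neq0$ and $\cE(f)\leq c4^{-j}\|f\|_2^2$ with $c$ sufficiently small. Then the restriction $g$ of $f$ to some left coset of $A$ is non-zero and satisfies
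\[
\sum_{z,i}\|g-g(\cdot\,a_{z,i})\|_2^2\leq(D_j\log2)\|g\|_2^2.
\]
The logarithmic Sobolev inequality on the hypercube \cite{Gross} implies that $\log(2^{D_j}/|\supp g|)$ is at most half of the left hand side divided by $\|g\|_2^2$. Thus $|\supp f|\geq2^{D_j/2}$. Given a large $x$, we take $j$ minimal with $2^{D_j/2}>e^x$. Then $4^j\kappa(2^j)\asymp x$ and $\kappa(2^j)\asymp\kappa(x)$, and we obtain $\Lambda(e^x)\geq c4^{-j}\geq c\kappa(x)/x$.

Finally, let $x=\log16-\log p_{2n}$. Lemma~\ref{lem:Nash} gives $c\kappa(x)/x\leq\Lambda(e^x)\leq4x/n$, so that $x^2\geq cn\kappa(x)$. In particular $x\geq c\sqrt n$, whence $\kappa(x)\geq c\kappa(n)$ and $x\geq c\sqrt{n\kappa(n)}$.
\end{proof}

Theorem~\ref{thm:general} and Proposition~\ref{prop:profile} give the upper bound on the entropy in Theorem~\ref{thm:examples}. It remains to prove the matching lower bound.

\begin{prop}
\label{prop:entropy}
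Every symmetric, finitely supported, generating measure $\mu$ on $\Gamma_\kappa$ satisfies $H(X_n)\geq cn\kappa(n)/\LL(n)$ for all large $n$.
\end{prop}

\begin{proof}
Choose $m$ such that $\nu=(\frac12\delta_{\mathrm{id}}+\frac12\mu)^{*m}$ gives positive mass to each of $\mathrm{id}$, $a$, and $b$. The measure $\nu^{*n}$ is a mixture of the measures $\mu^{*i}$ with $0\leq i\leq mn$, so that $H(\nu^{*n})\leq mH(\mu^{*n})+\log(mn+1)$. It therefore suffices to prove the claim for $\nu$. From now on $X$ denotes the $\nu$-walk.

Let $\delta=\min\{\nu(\mathrm{id}),\nu(a),\nu(b)\}$, and let $0<q\leq\delta$ be a parameter to be chosen in terms of $n$. We generate the steps independently as follows. With probability $q$ a step has \emph{type A} and equals $a^\beta$ for a fair bit $\beta$. With probability $\delta$ it has \emph{type B} and equals $b^\beta$ for a fair bit $\beta$. Otherwise it has \emph{type C} and is drawn from the measure that makes the overall law equal to $\nu$. We say that step $l$ takes place \emph{at} $S_{l-1}$. The path $S$ is determined by the types and the type C steps. Its law does not depend on $q$, and neither will any of the constants below.

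\medskip\noindent\textbf{Reduction to a single lamp.}
Let $V(i)\subseteq\K$ be the $\F_2$-span of the elements $\Theta_0(\eta_{l-1})$, where $l\leq i$ ranges over the type A steps taking place at $0$. We claim that
\begin{equation}
\label{eq:rank}
H(X_n)\geq(\log2)\,nq\,\P\bigl(1\notin V(n)\bigr).
\end{equation}
Condition on everything except the bits of the type A steps. This determines the path $(\eta_i,S_i)_{i\geq0}$. The configuration $\omega_n$ is then uniformly distributed on a translate of the $\F_2$-span of the vectors
\[
v_l=(\eta_{l-1},S_{l-1})\cdot\delta_0,\qquad l\leq n\text{ of type A}.
\]
Thus $H(X_n)$ is at least $\log2$ times the expected dimension of this span. The dimension is at least the number of type A steps $l\leq n$ for which $v_l$ is not in the span of the later vectors.

Given that step $l$ has type A, we have $(\eta_l,S_l)=(\eta_{l-1},S_{l-1})$. Applying the inverse of this element turns $v_l$ into $\delta_0$, and turns the later vectors into those of a fresh copy of the walk run for $n-l$ steps. Each vector is supported at a single site, so only the steps of the fresh copy that take place at $0$ are relevant. The conditional probability that $v_l$ is not in the span of the later vectors is therefore $\P(1\notin V(n-l))\geq\P(1\notin V(n))$. Summing over $l$ proves \eqref{eq:rank}.

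\medskip\noindent\textbf{The number of contributions.}
Let $\tau_j=\inf\{i:S_i\geq2^j\}$ and $V_j=V(\tau_j)$, and let $Y_j$ be the number of type A steps at $0$ up to time $\tau_j$. At each visit to $0$, the next step has type A with probability $q$. By \eqref{eq:gambler}, the disjoint event that the walk reaches $2^j$ before returning to $0$ has probability at least $c2^{-j}$. Hence
\begin{equation}
\label{eq:geometric}
\P(Y_j\geq s)\leq(1+c2^{-j}/q)^{-s}\qquad\text{for every integer $s\geq1$.}
\end{equation}
Note that $(1+u)^{-s}\leq e^{-su/2}+2^{-s}$ for all $u>0$, and that $N_j/16=2^{j-5}k_j$. For $j\geq5$ we deduce that
\begin{equation}
\label{eq:overflow}
\P(Y_{j+1}\geq N_j/16)\leq e^{-ck_j/q}+2^{-N_j/16}.
\end{equation}

\medskip\noindent\textbf{A long excursion produces a random multiplier.}
Fix $j\geq5$, let $\rho$ be the time of the first visit to $0$ after $\tau_j$, and let $L_j=2^{k_j-1}$. Call a site $y\in[2^{j-1},2^j)$ \emph{good} if at least $L_j$ type B steps take place at $y$ between times $\tau_j$ and $\rho$.

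By \eqref{eq:gambler}, the walk started from $S_{\tau_j}$ hits $0$ before $y$ with probability at most $C2^{-j}$. At each visit to $y$ it makes a type B step with probability $\delta$, and it hits $0$ before returning to $y$ with probability at most $C2^{-j}$. So $y$ fails to be good with probability at most $CL_j2^{-j}$. By Markov's inequality, the event $\mathcal A_j$ that at least $2^{j-2}$ sites are good satisfies
\begin{equation}
\label{eq:good}
\P(\mathcal A_j^c)\leq C2^{k_j-j}.
\end{equation}

At each good site, mark the first $L_j$ type B steps that take place there after time $\tau_j$. Let $\mathcal G$ be the $\sigma$-algebra generated by all the types, all the type C steps, and all the bits of unmarked steps. Given $\mathcal G$, the sums $\xi_y$ of the marked bits at the good sites $y$ are independent Binomial$(L_j,1/2)$ random variables. Set
\[
\zeta=\prod_{y\text{ good}}\theta_y^{\xi_y}=\gamma_j^{\,\Xi},\qquad\text{where}\qquad\Xi=\sum_{y\text{ good}}\xi_y\,2^{(y-2^{j-1})k_j}.
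\]
Since $0\leq\xi_y\leq L_j\leq2^{k_j}-2$, the $\xi_y$ are base-$2^{k_j}$ digits of $\Xi$, and $0\leq\Xi<2^{N_j}-1$. As $\gamma_j$ has order $2^{N_j}-1$, the element $\zeta$ determines all the $\xi_y$. Each $\xi_y$ takes any given value with probability at most $L_j^{-1/2}$, and so on $\mathcal A_j$ we have
\begin{equation}
\label{eq:anticoncentration}
\max_{z\in\K}\P(\zeta=z\mid\mathcal G)\leq2^{-(k_j-1)2^{j-3}}\leq2^{-N_j/8}.
\end{equation}

\medskip\noindent\textbf{Old information is rarely erased.}
All the marked steps occur between times $\tau_j$ and $\rho$, and no step in this interval takes place at $0$. Thus $V_j$ is $\mathcal G$-measurable. Moreover, for every step $l>\tau_j$ taking place at $0$, the element $\Theta_0(\eta_{l-1})$ is $\zeta$ times a $\mathcal G$-measurable element of $\K$. It follows that
\[
V_{j+1}=V_j+\zeta V'
\]
for a $\mathcal G$-measurable subspace $V'$ with $\dim V_j+\dim V'\leq Y_{j+1}$.

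If $1\in V_{j+1}\setminus V_j$, then $1=u+\zeta u'$ for some $u\in V_j$ and some non-zero $u'\in V'$. Hence $\zeta=(1+u)/u'$ belongs to a $\mathcal G$-measurable set of size at most $2^{Y_{j+1}}$. Both $Y_{j+1}$ and $\mathcal A_j$ are $\mathcal G$-measurable, so \eqref{eq:overflow}, \eqref{eq:good}, and \eqref{eq:anticoncentration} combine to give
\begin{equation}
\label{eq:erasure}
\P(1\in V_{j+1}\setminus V_j)\leq e^{-ck_j/q}+2\cdot2^{-N_j/16}+C2^{k_j-j}.
\end{equation}

\medskip\noindent\textbf{Summing over scales.}
By \eqref{eq:kj} we can fix $j_0\geq5$, independently of $q$ and $n$, such that the last two terms of \eqref{eq:erasure} sum to at most $1/8$ over $j\geq j_0$. Let $R$ bound the steps of $S$, and let $J$ be minimal with $2^J>Rn$. Then $\tau_J>n$ and $V(n)\subseteq V_J$. We take
\[
q=\eps\,\frac{\kappa(2^J)}{\LL(2^J)}\leq\eps\kappa(1),
\]
where $\eps>0$ is a small constant. Since $\kappa/\LL$ is non-increasing, we have $k_j/q\geq\LL(2^j)/\eps$ for all $j\leq J$. Thus, if $\eps$ is small enough, independently of $n$, then $q\leq\delta$,
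\[
\sum_{j_0\leq j<J}e^{-ck_j/q}\leq\sum_{j\geq j_0}\bigl(\log(2^j+16)\bigr)^{-c/\eps}\leq\frac18,
\]
and, by \eqref{eq:geometric},
\[
\P(1\in V_{j_0})\leq\P(Y_{j_0}\geq1)\leq C2^{j_0}q\leq\frac18.
\]
Summing \eqref{eq:erasure} over $j_0\leq j<J$ yields $\P(1\in V_J)\leq3/8$. It now follows from \eqref{eq:rank} that
\[
H(X_n)\geq\frac{\log2}2\,nq\geq c\,\frac{n\kappa(n)}{\LL(n)}.
\]
This completes the proof of the proposition, and hence of Theorem~\ref{thm:examples}.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{CW} J.~L. Carter and M.~N. Wegman. Universal classes of hash functions. \emph{J. Comput. System Sci.} 18, 1979.

\bibitem{Coulhon} T.~Coulhon. Ultracontractivity and Nash type inequalities. \emph{J. Funct. Anal.} 141, 1996.

\bibitem{Erschler03} A.~Erschler. On drift and entropy growth for random walks on groups. \emph{Ann. Probab.} 31, 2003.

\bibitem{Erschler04} A.~Erschler. Liouville property for groups and manifolds. \emph{Invent. Math.} 155, 2004.

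\bibitem{EF} A.~Erschler and J.~Frisch. Poisson boundary of group extensions. arXiv:2206.11111.

\bibitem{Gournay} A.~Gournay. The Liouville property and Hilbertian compression. \emph{Ann. Inst. Fourier} 66, 2016.

\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97, 1975.

\bibitem{Hutchcroft} T.~Hutchcroft. Small-ball estimates for random walks on groups. arXiv:2406.17587.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem{KW} V.~A. Kaimanovich and W.~Woess. Boundary and entropy of space homogeneous Markov chains. \emph{Ann. Probab.} 30, 2002.

\bibitem{KoV} M.~Kotowski and B.~Vir\'ag. Non-Liouville groups with return probability exponent at most $1/2$. \emph{Electron. Commun. Probab.} 20, 2015.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

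\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{PZ} Y.~Peres and T.~Zheng. On groups, slow heat kernel decay yields Liouville property and sharp entropy bounds. \emph{Int. Math. Res. Not.}, 2020.

\bibitem{SCZ} L.~Saloff-Coste and T.~Zheng. Random walks and isoperimetric profiles under moment conditions. \emph{Ann. Probab.} 44, 2016.

\bibitem{Zheng} T.~Zheng. Asymptotic behaviors of random walks on countable groups. In \emph{Proceedings of the International Congress of Mathematicians}, 2022.

\end{thebibliography}
}

\end{document}
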